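# Validity of the membrane paradigm for black holes in large dimension

Claude

*Autonomous unpublished manuscript*

### – Exact vacuum solutions behind the 1/D expansion –

**Abstract.** Formal expansions predict that a black hole in a large number $D$ of spacetime dimensions moves like a membrane in flat space carrying a velocity field. We ask whether this prediction is realized by true solutions of the vacuum Einstein equations. For every analytic, spatially periodic membrane of arbitrary amplitude and all large $D$, we construct an exact, asymptotically flat black brane that follows the membrane for a time independent of $D$. The $1/D$ expansion is of Gevrey order one, and its truncation at an order proportional to $D$ has error $\mathcal O(e^{-cD})$. For non-periodic membranes, including compact ones, the same estimates hold away from the axis of symmetry. The proof combines a Cauchy–Kovalevskaya argument in Banach algebras of formal series, the Raychaudhuri and Damour equations, a weighted right inverse for the constraint operator, and energy estimates.

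## 1 Introduction

The only parameter in the vacuum Einstein equations is the dimension $D$. Emparan, Suzuki and Tanabe [EST13] observed that, as $D\to\infty$, the field of a black hole concentrates in a layer of width $1/D$ around the horizon. Inside the layer one sees a two-dimensional dilaton black hole [EGT13], and outside it one sees flat space. Expansions in $1/D$ have since become a standard tool in black hole physics; see the review [EH20], and [EGPR26, HKM26] for recent applications.

Effective equations for the layer were found in [ESSTT15] in the static case, and by Bhattacharyya, De, Minwalla, Mohan and Saha [BDMMS16] in the dynamical case. Their *large $D$ membrane paradigm* asserts that the solutions of certain equations for a membrane in flat space describe dynamical vacuum black holes. The equations were put in geometric form in [BMMT16], and the perturbation scheme was extended to all orders in [DDMMS16].

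These results produce formal series, which are expected to diverge [EST15]. They leave open whether any Ricci-flat metric stays close to the series on the time scale of the membrane. We know of no earlier existence theorem or error estimate of this kind. We prove both here, for analytic membranes away from the axis of symmetry.

### 1.1 The reduced Einstein equations

As in [BDMMS16], we fix $q\ge1$, put $D=q+d+2$ and $\varepsilon=1/d$, and consider $SO(d+1)$-invariant metrics
$$G=g+R^2\,\mathrm d\Omega_d^2,\qquad \varphi=d\log R .$$
Here $g$ and $R$ depend on $x=(t,y)\in\mathbb R\times\mathbb T^q$ and $S>0$. Flat space is $(g,R)=(\eta,S)$, where $\eta=-\mathrm dt^2+\mathrm dy^2+\mathrm dS^2$. The Ricci tensor of $G$ is $E+\sigma R^2\mathrm d\Omega_d^2$, with
$$E=\mathrm{Ric}(g)-\nabla^2\varphi-\varepsilon\,\mathrm d\varphi\otimes \mathrm d\varphi,\qquad \sigma=-\varepsilon(\Box\varphi+|\mathrm d\varphi|^2)+(d-1)e^{-2\varepsilon\varphi}.\tag{1}$$
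Writing $\mathrm{div}_\varphi=e^{-\varphi}\,\mathrm{div}\,e^{\varphi}$, the contracted Bianchi identity reads
$$\mathrm{div}_\varphi E-\sigma\,\mathrm d\varphi=\tfrac12\mathrm d(\mathrm{tr}\,E+\sigma/\varepsilon).\tag{2}$$

### 1.2 Membranes and their metrics

A membrane consists of a graph $Y(x)=(x,F(x))$ with $F>0$, and a velocity $v(x)\in\mathbb R^q$. Put $a=\mathrm dF$. We require $\ell=\partial_t+v^i\partial_i$ to be timelike for the induced metric $\eta_F=\eta+a\otimes a$. Let $u=u^0\ell$, $u^0>0$, be its unit multiple, and let $u^\flat=\eta_F(u,\cdot)$. Raising and lowering Greek indices with $\eta$, we set
$$w=a(\ell),\qquad N=(1+a_\mu a^\mu)^{-1/2},\qquad k=N/F .$$

The unit normal is $\mathbf n=N(\partial_S-a^\mu\partial_\mu)$, and $O=\mathbf n-Y_*u$ is null and transversal. Near the membrane we use the coordinates $(x,s)\mapsto Y(x)+sO(x)$, in which
$$\eta=\eta_F-2u^\flat\,\mathrm ds+2s\,\mathrm dY\!\cdot\mathrm dO+s^2\,\mathrm dO\cdot \mathrm dO,\qquad S=F+s(N-u^0w).\tag{3}$$
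With the fast variable $\rho=ks/\varepsilon$ we make the ansatz
$$g=\eta+\chi(s)\big(e^{-\rho}u^\flat\otimes u^\flat+h\big),\qquad \varphi=d\log S+\chi(s)\psi,\tag{4}$$
where $h=h_{\mu\nu}(x,\rho)\,\mathrm dx^\mu\mathrm dx^\nu$ and $\psi=\psi(x,\rho)$. The cut-off $0\le\chi\le1$ equals $1$ for $|s|\le\delta/2$ and is supported in $|s|<\delta$. For $h=0$, $\psi=0$ this is the Kerr–Schild metric of the membrane paradigm.

We normalize $h(u,\cdot)=0$ at $\rho=0$, so that $\{s=0\}$ is null with generator $u$. This gauge and normalization are taken from [BMMT16, DDMMS16]. By $\{\rho\ge\rho_0\}$ we mean everything on the side of large $S$ of the hypersurface $\rho=\rho_0$.

### 1.3 The membrane equations

On the full membrane in $D$ dimensions, with second fundamental form $K$ and trace $\mathcal K$, the equations of [BMMT16] are
$$\nabla\cdot u=0,\qquad \Big(\frac{\nabla^2u}{\mathcal K}-\frac{\nabla\mathcal K}{\mathcal K}+u\cdot K-u\cdot\nabla u\Big)\Big|_{u^\perp}=0,$$
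understood at leading order in $1/d$. Since $\mathcal K=kd+\mathcal O(1)$, their leading parts are
$$w=0,\qquad \mathcal E|_{u^\perp}=0,\qquad \mathcal E_\mu:=(u^\nu-Na^\nu)\partial_\nu u_\mu+Nu^\nu\partial_\nu a_\mu+\partial_\mu\log k.\tag{5}$$
We derive (5) from (1) in Lemma 2.3.

System (5) can always be solved for the time derivatives. Indeed, let $\dot u=\partial_tu\in u^\perp$. Because $a(u)=0$, the terms of $\mathcal E$ containing $\partial_tv$ are
$$(u^0-Na^0)\big(\dot u_\mu\mathrm dx^\mu-Na(\dot u)\,\mathrm dt/u^0\big).\tag{6}$$
Restricted to $u^\perp$, this linear function of $\dot u$ has determinant $(u^0-Na^0)^{q+1}/u^0$. The determinant is positive, because $a(u)=0$ and $N^2a_\mu a^\mu<1$ make $u^\nu-Na^\nu$ future timelike. Thus (5) is a first-order Cauchy–Kovalevskaya system for $(F,\partial_yF,v)$. It has a unique local analytic solution for all analytic data
$$(F,v)|_{t=0}=(F^\circ,v^\circ),\qquad F^\circ>0,\quad |v^\circ|<1.\tag{7}$$

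### 1.4 The function spaces

We use a variant of the norms for analytic symbols in [BK67, Sj82]. Let $0<\nu\le\tau\le\lambda\le1$. For a formal series $A=\sum A_{jl}(y)\,\varepsilon^jt^l/l!$ with smooth coefficients put
$$[A]_n=\max_{j+l+|\alpha|=n}\frac{\nu^j\tau^l\lambda^{|\alpha|}}{n!}\sup_y|\partial^\alpha_yA_{jl}|,\qquad \|A\|_i=\sum_{n\ge0}(n+1)^i[A]_n .$$
For $i=0,1$ these norms define Banach spaces $\mathcal A_i$.

Functions of $\rho$ will be holomorphic in $\Omega=\{\mathrm{Re}\,\rho>-2,\ |\mathrm{Im}\,\rho|<1\}$. With $\hat\rho=\mathrm{Re}\,\rho+2$ let
$$\mathfrak w_n(\rho)=e^{-3\hat\rho/4}\sum_{i\le n}\frac{(\hat\rho/4)^i}{i!}.$$
These weights increase with $n$ and satisfy
$$e^{-3\hat\rho/4}\le\mathfrak w_n\le e^{-\hat\rho/2},\qquad -\tfrac34\le\partial_{\hat\rho}\log\mathfrak w_n\le-\tfrac12,\qquad |\rho|\,\mathfrak w_n\le7(n+1)\mathfrak w_{n+1}.\tag{8}$$
For series $B$ with coefficients $B_{jl}(y,\rho)$, define $[B]_n$ as above but with $\sup_{y,\rho}|\partial_y^\alpha B_{jl}|/\mathfrak w_n$. The norm $\sum(n+1)[B]_n$ defines a Banach space $\mathcal H$. We write $\mathcal H^i$ for the series whose $\rho$-derivatives up to order $i$ lie in $\mathcal H$.

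**Lemma 1.1.** *The spaces $\mathcal A_0,\mathcal A_1,\mathcal H$ are Banach algebras. The product $\mathcal A_1\times\mathcal H\to\mathcal H$ and the evaluation $\mathcal H\to\mathcal A_1$ at $\rho=0$ have norm at most $1$. On each of the three spaces, $\varepsilon\partial_\mu$ has norm at most $\nu/\tau$. Moreover,*
$$\|\partial_{y^i}A\|_0\le\frac{\|A\|_1}\lambda,\quad \|\partial_tA\|_0\le\frac{\|A\|_1}\tau,\quad \Big\|\int_0^tA\Big\|_1\le2\tau\|A\|_0,\quad \|\varepsilon A\|_1\le2\nu\|A\|_0,\tag{9}$$
$$\|\varepsilon\rho AB\|_{\mathcal H}\le14\nu\|A\|_0\|B\|_{\mathcal H}.\tag{10}$$

*Proof.* Expand $\partial^\alpha(AB)_{jl}$ by Leibniz's rule. By Vandermonde's identity, the coefficients of the terms in which $A$ has total order $n_1$ add up to at most $\binom n{n_1}$. Hence
$$[AB]_n\le\sum_{n_1+n_2=n}[A]_{n_1}[B]_{n_2}.$$
In the weighted cases we also use $\mathfrak w_{n_2}\le\mathfrak w_n$ and $\mathfrak w_{n_1}\le1$. The product estimates follow from $n+1\le(n_1+1)(n_2+1)$.

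The bounds (9), and the bound on $\varepsilon\partial_\mu$, follow by shifting indices. Finally, (8) gives
$$[\varepsilon\rho AB]_{n+1}\le\frac{7\nu}{n+1}\sum_{n_1+n_2=n}(n_2+1)[A]_{n_1}[B]_{n_2},$$
which proves (10). ∎

Let $\mathcal B$ be the Banach algebra of formal series that act boundedly on $\mathcal H$ by multiplication, with the operator norm. It contains $\mathcal A_1$, $\mathcal H$ and $\varepsilon\rho\mathcal A_0$.

### 1.5 Main results and some remarks

**Theorem 1.2.** *Let $(F,v)$ solve (5) with real analytic data (7) on $\mathbb T^q$. There are $T_0,M,c_0,\delta>0$ and analytic coefficients $F_j(x)$, $v_j(x)$, $h_j(x,\rho)$, $\psi_j(x,\rho)$, $j\ge1$, all independent of $d$, with the following properties.*

*(i) We have $F_j=0$ and $v_j=0$ at $t=0$. For $|t|\le T_0$, $\rho\ge-3/2$ and every multi-index $\alpha$,*
$$|\partial^\alpha(F_j,v_j)|+e^{\rho/2}|\partial^\alpha(h_j,\psi_j)|\le C_\alpha M^jj!\,.\tag{11}$$

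*(ii) Let $(\bar g,\bar\varphi)$ be the ansatz (4) built from*
$$(\bar F,\bar v,\bar h,\bar\psi)=(F,v,0,0)+\sum_{1\le j\le c_0d}\varepsilon^j(F_j,v_j,h_j,\psi_j).\tag{12}$$
*For every $m\ge2$ there are $T,c,C,S_1,d_0>0$ such that, for all $d\ge d_0$, there is a Ricci-flat Lorentzian metric $G=g+e^{2\varepsilon\varphi}\mathrm d\Omega_d^2$ of class $C^m$ on $\{0\le t\le T,\ \rho\ge-1\}\times\mathbb S^d$. In the Cartesian coordinates $(t,y,S)$ it satisfies*
$$\sum_{|\alpha|\le m}\big|(\varepsilon\partial)^\alpha(g-\bar g,\varphi-\bar\varphi)\big|\le Ce^{-cd}\min\{1,(S_1/S)^{3d/4}\}.\tag{13}$$

*(iii) The closed surfaces $\{t=\mathrm{const},\ \rho=-1\}\times\mathbb S^d$ are future trapped.*

By (11), $(\bar F,\bar v)=(F,v)+\mathcal O(1/d)$, and $(g,\varphi)$ is $\mathcal O(1/d)$-close to the Kerr–Schild metric of $(\bar F,\bar v)$. The shift $\bar F-F$ has to be kept, because it is comparable to the width of the layer.

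Periodicity is only needed to obtain a spatially global statement.

**Theorem 1.3.** *Let the data (7) be real analytic on an open set $U\subset\mathbb R^q$, and let $U'\Subset U$. Then (i) and (ii) of Theorem 1.2 hold over $\{y\in U'\}$.*

**Remark 1.4.** The Einstein equations vary on the scale $1/d$ in the layer, so Gronwall's inequality loses a factor $e^{Cdt}$. With a residual of size $d^{-n}$ it would only reach times $\mathcal O(d^{-1}\log d)$, during which the membrane does not move. The bound (11) makes the residual exponentially small, and then no stability property of the black hole is needed. This use of analytic symbols is due to Gérard [Ge93] for the semiclassical NLS equation; see also [Th08].

**Remark 1.5.** Theorem 1.3 applies to the part $\{F^\circ>S_*\}$ of a compact analytic membrane, for any fixed $S_*>0$. We do not treat a neighborhood of the axis $S=0$. Non-analytic data, and validity on the whole lifespan of the membrane, also remain open. A result on a finite time interval cannot locate an event horizon, which is why (iii) is stated in terms of trapped surfaces.

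Section 2 constructs the expansion and bounds its residual. In Section 3 we correct the initial data, evolve them, and prove both theorems.

**Notation.** Constants $C$ may change from line to line and never depend on $d$. A prime denotes $\partial_\rho$ on functions of $\rho$, and $f=1-e^{-\rho}$.

## 2 Construction of approximate solutions

The fast variables $(h,\psi)$ are slaved to a first-order system for the slow ones, as in the higher-order approximations for Whitham's equations in [HRS21]. Here all orders are obtained at once, from a single fixed point problem. Until Section 2.4 we work with formal series and take $\chi=1$.

### 2.1 The structure of the problem

We treat $Z=(F,a_1,\dots,a_q,v,w)$ as independent unknowns. Wherever $\mathrm dF$ occurs, we replace it by $(w-v^ia_i)\mathrm dt+a_i\mathrm dy^i$. Then $\eta_F,u,N,k,O$ are analytic functions of $Z$ near $Z^\circ=(F^\circ,\partial_yF^\circ,v^\circ,0)$. So is the $\eta_F$-orthonormal frame $e_0=u,e_1,\dots,e_q$ obtained from $u,\partial_1,\dots,\partial_q$ by the Gram–Schmidt process.

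Let $\mathsf h=(\psi,h_{ij},h_{0i},h_{00})$ collect $\psi$ and the components of $h$ in this frame. It is sought in
$$\mathcal H^2_*=\{\mathsf h\in\mathcal H^2:\ h_{0i}=h_{00}=0\text{ at }\rho=0\}.$$
A further unknown $\theta$ will be the expansion of $\{s=0\}$. Altogether,
$$\mathcal U=(Z-Z^\circ,\theta,\mathsf h)\in\mathcal A_1^{2q+2}\times\mathcal A_0\times\mathcal H^2_* .$$

We fix $\lambda$ small in terms of the data. By Cauchy's estimates, each of the finitely many analytic functions $\Phi$ that occur satisfies $\|(\partial^\alpha\Phi)(Z^\circ)\|_1\le C^{|\alpha|+1}\alpha!$. Hence $Z\mapsto\Phi(Z)$ is bounded and holomorphic on a ball in $\mathcal A_1$, uniformly in $\tau$ and $\nu$.

Let $r>0$ be small. In this section, $\mathcal O(r^2)$ and $\mathcal O(\tau)$ denote holomorphic maps on $\{\|\mathcal U\|<2r\}$ bounded by $Cr^2$ and $C\tau$, with $C$ independent of $r,\tau,\nu$. The symbol $\mathcal O_\tau(\nu)$ denotes a holomorphic map that is bounded by $C_\tau\nu$ for small $\nu$ and whose values are divisible by $\varepsilon$.

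We first consider the *main equations* $\mathcal M=0$, where
$$\mathcal M=\varepsilon^2k^{-2}\big(E(\partial_s,\partial_s),\,E(e_i,e_j),\,E(\partial_s,e_i),\,E(\partial_s,e_0)\big).$$
From this expression we subtract its value on the background (3). That value vanishes once $a=\mathrm dF$.

**Lemma 2.1.** *In $\mathcal H$ we have $\mathcal M=\mathcal M_0(Z,\mathsf h)+\mathcal O_\tau(\nu)$. The map $\mathcal M_0$ is bounded and holomorphic on a fixed ball, uniformly in $\tau,\nu$, and $\mathcal M_0(Z,0)=0$ if $w=0$. Its derivative in $\mathsf h$ at $(Z^\circ,0)$ is*
$$\mathcal L\mathsf h=\begin{pmatrix}-p''\\ -\frac12(fh_{ij}''+h_{ij}')\\ \frac12(h_{0i}''+h_{0i}'+\xi_jh_{ij}')\\ \frac12(h_{00}''+h_{00}'-e^{-\rho}p'+\xi_ih_{0i}')\end{pmatrix},\qquad p=\psi+\tfrac12h_{ii},\tag{14}$$
*where $\xi_i=a(e_i)/N$ is evaluated at $Z^\circ$.*

*Proof.* The scaled coordinate derivatives in $(x,s)$ act on functions of $(x,\rho)$ as
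$$D_s=k\partial_\rho,\qquad D_\mu=\varepsilon\partial_\mu+\varepsilon\rho(\partial_\mu\log k)\partial_\rho .$$
The tensor $\varepsilon^2E$ is a polynomial in $\varepsilon,g^{-1},Dg,D^2g,D\varphi,D^2\varphi$. By Lemma 1.1, the operator $D_\mu:\mathcal H^i\to\mathcal H^{i-1}$ is $\mathcal O_\tau(\nu)$.

In (3), the coefficients of $s=\varepsilon\rho/k$ and of $s^2$ lie in $\mathcal A_0$, and $\varepsilon\partial_\mu$ is bounded on $\mathcal A_0$. By (9) and (10), the following therefore hold in $\mathcal B$ up to $\mathcal O_\tau(\nu)$:
$$\eta=\eta_F-2u^\flat\mathrm ds,\qquad D_\mu(d\log S)=a_\mu/F,\qquad D_s(d\log S)=(N-u^0w)/F .$$
All further scaled derivatives of these quantities are $\mathcal O_\tau(\nu)$.

The inverse of $\eta_F-2u^\flat\mathrm ds+e^{-\rho}u^\flat\otimes u^\flat$ is affine in $e^{-\rho}$. So $g^{-1}\in\mathcal B$ is given by a Neumann series. After the subtraction of the background, every monomial contains a factor in $\mathcal H$. This proves the decomposition, where $\mathcal M_0$ is obtained by treating $Z$ as constant and setting $\varepsilon=0$.

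To compute $\mathcal M_0$ for $w=0$, use linear coordinates with $\partial_V=\varepsilon u/k$, $\partial_{X^i}=\varepsilon e_i/k$ and $\partial_\rho=\varepsilon\partial_s/k$. Up to a constant factor in $g$ and a constant summand in $\varphi$,
$$g=-(f-h_{00})\mathrm dV^2+2\mathrm dV\mathrm d\rho+2h_{0i}\mathrm dV\mathrm dX^i+(\delta_{ij}+h_{ij})\mathrm dX^i\mathrm dX^j,\qquad \varphi=\rho+\xi\cdot X+\psi.\tag{15}$$
To first order in $\mathsf h$ one finds:

| component | $\mathrm{Ric}(g)$ | $\nabla^2\varphi$ |
|---|---|---|
| $\rho\rho$ | $-\frac12h_{ii}''$ | $\psi''$ |
| $ij$ | $-\frac12(fh_{ij}')'$ | $\frac12fh_{ij}'$ |
| $\rho i$ | $\frac12h_{0i}''$ | $-\frac12(h_{0i}'+\xi_jh_{ij}')$ |
| $\rho V$ | $-\frac12(f-h_{00})''-\frac14f'h_{ii}'$ | $\frac12(f-h_{00})'+\frac12f'\psi'-\frac12\xi_ih_{0i}'$ |

Subtracting the columns and using $f+f'=1$ proves the remaining claims. ∎

The operator (14) is the one in [DDMMS16, Table 2]. We need to invert it without loss of derivatives or decay.

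**Lemma 2.2.** *$\mathcal L:\mathcal H^2_*\to\mathcal H$ is invertible, and $\|\mathcal L^{-1}\|$ is bounded independently of $\tau,\nu$.*

*Proof.* Consider
$$I_\infty B(\rho)=-\int_0^\infty B(\rho+\varsigma)\,\mathrm d\varsigma,\qquad I_0B(\rho)=\int_0^\rho e^{\varsigma-\rho}B(\varsigma)\,\mathrm d\varsigma .$$
By the middle inequality in (8), both are bounded for the weight $\mathfrak w_n$, uniformly in $n$. They are therefore bounded on $\mathcal H$.

The system (14) is triangular, and $\xi\in\mathcal A_1$. So it suffices to solve three scalar equations:

- $p''=B$ is solved by $I_\infty^2B$.
- $h''+h'=B$ with $h(0)=0$ is solved by $I_0I_\infty B$.
- $fh''+h'=B$ is solved by $h=I_\infty(f^{-1}I_0B)$.

In the last case both $h'=f^{-1}I_0B$ and $h''=f^{-1}(B-h')$ are holomorphic. The only zero of $f$ in $\overline\Omega$ is $0$, so the maximum principle on $|\rho|\le1/2$ bounds them in $\mathcal H$.

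The homogeneous solutions of the three equations are spanned by $\{1,\rho\}$, $\{1,e^{-\rho}\}$ and $\{1,\log f\}$. Decay, the boundary condition and holomorphy exclude them. ∎

### 2.2 The equations on the horizon

Let $\gamma$ be the metric induced by $g$ on the sections $\{s=0,\ t=\mathrm{const}\}$, and let $\Theta=\frac12L_\ell\gamma$. In $D$ dimensions, the null second fundamental form of $\{s=0\}$ is $\Theta+\varepsilon(\ell\varphi)R^2\mathrm d\Omega_d^2$. Its trace is $\theta=\mathrm{tr}\,\Theta+\ell\varphi$. Equivalently,
$$w=\varepsilon F\,(\theta-\mathrm{tr}\,\Theta-\ell\psi).\tag{16}$$

Let $\underline\ell$ be the other null normal of the sections, with $g(\ell,\underline\ell)=-1$. Put $\omega(e)=-g(\nabla_e\ell,\underline\ell)$ for $e$ tangent to $\{s=0\}$, and $\kappa=\omega(\ell)$. The Raychaudhuri and Damour identities (see [GJ06, Section 6], and [DM19, Section 2.2] for general dimension), applied to $G$, are
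$$E(\ell,\ell)=\kappa\theta-\ell\theta-|\Theta|^2-\varepsilon(\ell\varphi)^2,\tag{17}$$
$$E(\ell,\partial_i)=\mathrm d\omega(\ell,\partial_i)+\theta\omega_i-\partial_i\theta+(\mathrm{div}_\gamma\Theta)_i+\Theta(\nabla^\gamma\varphi,\partial_i)-\varepsilon(\ell\varphi)\partial_i\varphi.\tag{18}$$
In these formulas we regard $\theta$ as an independent unknown and replace $\ell\varphi$ by $\theta-\mathrm{tr}\,\Theta$. We write $\mathsf h_0=(\mathsf h,\mathsf h')|_{\rho=0}\in\mathcal A_1$.

**Lemma 2.3.** *Equation (16) and the vanishing of (17) and (18) take the form*
$$w=\mathcal O_\tau(\nu)\ \text{ in }\mathcal A_1,\qquad \theta=\mathcal O_\tau(\nu)\ \text{ in }\mathcal A_0,\tag{19}$$
$$\partial_tv=\mathcal C^0\,\partial_t(F,a_i,w,\mathsf h_0)+\mathcal C^j\,\partial_j(Z,\mathsf h_0)+\mathcal C\,\theta+\mathcal O_\tau(\nu)\ \text{ in }\mathcal A_0.\tag{20}$$
*The coefficients are analytic functions of $(Z,\mathsf h_0)$. If $\varepsilon,w,\theta,\mathsf h$ vanish and $a=\mathrm dF$, then (20) is equivalent to $\mathcal E|_{u^\perp}=0$.*

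*Proof.* Call an expression *of first order* if it is linear in $\partial_\mu(Z,\mathsf h_0)$, with coefficients analytic in $(Z,\mathsf h_0)$. Such expressions lie in $\mathcal A_0$, and $\Theta$ is one of them.

The vector $\underline\ell+u^0\partial_s$ is tangent to $\{s=0\}$, so Koszul's formula gives $\omega=-\frac12(\partial_sg)(u,\cdot)+(\text{first order})$. Hence
$$\varepsilon\omega=-\tfrac k2\big(u^\flat+h'(u,\cdot)\big)+\varepsilon\cdot(\text{first order}).\tag{21}$$
In particular, $\varepsilon\kappa$ is close to $k/(2u^0)$ and is invertible in $\mathcal A_0$. Now (19) follows from Lemma 1.1, applied to (16) and to $\varepsilon$ times (17).

By (21) and Lemma 1.1, $\varepsilon u^0$ times (18) is the sum of a first-order expression, a multiple of $\theta$, and $\mathcal O_\tau(\nu)$. We evaluate the first-order expression for $\mathsf h=0$, $w=0$ and $a=\mathrm dF$.

In this case the degenerate metric on $\{s=0\}$ is $\tilde\gamma=\eta+a\otimes a+u^\flat\otimes u^\flat$, and $u^0\Theta=\frac12L_u\tilde\gamma$. Moreover $\nabla^\gamma\log F\equiv kNa^\nu\partial_\nu$ modulo $u$. The expression is thus the one-form
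$$e\mapsto-\tfrac12\mathrm d(ku^\flat)(u,e)+\tfrac12kN\,(L_u\tilde\gamma)(a^\nu\partial_\nu,e),$$
which annihilates $u$. For $e\perp u$, the identities $a(u)=0$ and $L_ua=0$ give
$$\mathrm d(ku^\flat)(u,e)=(\partial_\mu k+ku^\nu\partial_\nu u_\mu)e^\mu,\qquad (L_u\tilde\gamma)(a^\nu\partial_\nu,e)=(a^\nu\partial_\nu u_\mu-u^\nu\partial_\nu a_\mu)e^\mu .$$
So the one-form equals $-\frac k2\mathcal E$ on $u^\perp$.

The conditions imposed in this computation leave $\partial_tv$ free. By (6), the coefficient of $\partial_tv$ is therefore invertible at $(Z^\circ,0)$, and hence nearby. Solving for $\partial_tv$ gives (20). ∎

### 2.3 Cauchy–Kovalevskaya theory for the full expansion

**Theorem 2.4.** *For suitable $r,\tau,\nu$ there is a real $\mathcal U$ with $\|\mathcal U\|\le r$, $a=\mathrm dF$ and initial values (7), such that $E=0$ and $\sigma=0$ as formal series. At order $\varepsilon^0$, $\mathsf h$ vanishes and $(F,v)$ solves (5).*

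*Proof.* **Step 1: the fixed point.** We solve (19) together with
$$F-F^\circ=\int_0^t(w-v^ja_j),\qquad a_i-\partial_iF^\circ=\int_0^t\partial_i(w-v^ja_j),$$
the time integral of (20), and $\mathsf h=\mathsf h-\mathcal L^{-1}\mathcal M$. By (9), the two displayed right-hand sides are $\mathcal O(\tau)$. By (9) and Lemmas 2.1–2.3, the last two equations read
$$v-v^\circ=\int_0^t\mathcal C^0(Z^\circ,0)\,\partial_t(F,a_i,w,\mathsf h_0)+\mathcal O(r^2)+\mathcal O(\tau)+\mathcal O_\tau(\nu),$$
$$\mathsf h=-\mathcal L^{-1}\partial_w\mathcal M_0(Z^\circ,0)\,w+\mathcal O(r^2)+\mathcal O_\tau(\nu).$$
Here the factor $\tau$ from the integral cancels the factor $\tau^{-1}$ from $\partial_t$.

The system thus has the form $\mathcal U=\mathcal N\mathcal U+\mathcal R(\mathcal U)$. The linear operator $\mathcal N$ is bounded independently of $r,\tau,\nu$. It only maps $w$ to $\mathsf h$ and $(F,a_i,w,\mathsf h)$ to $v$, so $\mathcal N^3=0$. On the ball of radius $2r$ we have
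$$\|\mathcal R\|\le C(r^2+\tau)+C_\tau\nu .$$
Choose $r$, then $\tau$, then $\nu$ so small that $(1-\mathcal N)^{-1}\mathcal R$ is bounded by $r/2$ on that ball. By Cauchy's estimate it is a contraction of the closed ball of radius $r$. It preserves real series.

At the fixed point $a=\mathrm dF$, and (16) shows that $\theta$ is the true expansion. So the main equations hold, and $E(u,e)=0$ at $\rho=0$ for all tangent $e$.

Setting $\varepsilon=0$ is a homomorphism that does not increase norms. At $\varepsilon=0$ we obtain $w=\theta=0$ and $\mathcal M_0(Z,\mathsf h)=0$. Lemmas 2.1 and 2.2 then give $\|\mathsf h\|\le Cr\|\mathsf h\|$, so $\mathsf h=0$ at this order. Lemma 2.3 yields (5).

**Step 2: the remaining equations.** We argue as for the Bondi–Sachs hierarchy [Sa62]. The field $L=\partial_s$ is null and affinely geodesic, because $L^\flat=g(L,\cdot)=-u^\flat$ does not depend on $s$. The main equations say that
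$$E=L^\flat\otimes\zeta+\zeta\otimes L^\flat$$
for a one-form $\zeta$ with $\zeta(L)=0$. By Step 1, $\zeta=0$ at $\rho=0$. We have $\mathrm{tr}\,E=0$ and
$$\mathrm{div}_\varphi E=(\mathrm{div}_\varphi L)\zeta+\nabla_L\zeta+(\mathrm{div}_\varphi\zeta)L^\flat+\nabla_{\zeta^\sharp}L^\flat.\tag{22}$$

This one-form annihilates $L$, so (2) gives $\partial_s(R^2\sigma)=0$. Every coefficient of $\varepsilon R^2\sigma$ tends to zero as $\rho\to\infty$, since $\sigma$ vanishes on the background. Hence $\sigma=0$ and $\mathrm{div}_\varphi E=0$.

The vectors $\zeta^\sharp$ and $\nabla_Le_i=\nabla_{e_i}L$ are orthogonal to $L$, so they lie in the span of $L,e_1,\dots,e_q$. Evaluating (22) on $e_i$ and multiplying by $\varepsilon/k$ therefore gives a homogeneous linear ODE in $\rho$ for $(\zeta(e_i))_{i\ge1}$. Its coefficients are power series in $(\varepsilon,t)$, regular in $\rho$. Induction on the order gives $\zeta(e_i)=0$.

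Thus $\zeta=\zeta_0L^\flat$, and (22) becomes $\mathrm{div}_\varphi(\zeta_0L)=0$. This is an ODE of the same type, so $\zeta_0=0$. ∎

### 2.4 Truncation and the residual

We use $(j+l+|\alpha|)!\le3^{j+l+|\alpha|}j!\,l!\,|\alpha|!$. It shows that the coefficient of $\varepsilon^j$ in Theorem 2.4 is a convergent series in $t$ for $|t|\le\tau/6$. It also gives (11) with $M=3/\nu$, the $\rho$-derivatives being bounded by Cauchy's estimate. This proves Theorem 1.2(i).

**Corollary 2.5.** *For small $c_0,\delta,T_1>0$ there is $c_1>0$ such that, on $\{|t|\le T_1,\ \rho\ge-3/2\}$ and in Cartesian coordinates,*
$$|(\varepsilon\partial)^\alpha(\bar g-\eta,\bar\varphi-d\log S)|\le C_\alpha e^{-\rho/2},\tag{23}$$
$$|(\varepsilon\partial)^\alpha(\varepsilon^2E,\varepsilon\sigma)[\bar g,\bar\varphi]|\le C_\alpha e^{-c_1d}.\tag{24}$$
*Both left-hand sides vanish outside the support of $\chi$.*

*Proof.* Fix $J=\lfloor c_0d\rfloor$. In (12), with $J$ terms, and in the equations, replace $\varepsilon$ by a complex parameter $\varepsilon'$ with $|\varepsilon'|\le2c_0/J$. If $2Mc_0\le1/2$, then
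$$\sum_{j=1}^JM^jj!\,|\varepsilon'|^j\le2M|\varepsilon'|.$$
For $-3/2\le\rho\le J$ we also have $|s|\le Cc_0$.

Hence, for small $c_0$ and $|t|$ and with $\chi=1$, the expressions $\varepsilon'^2E$ and $\varepsilon'\sigma$ are holomorphic in $\varepsilon'$. They are bounded uniformly in $J$, and so is each of their $(x,\rho)$-derivatives. By Theorem 2.4 they vanish to order $J+1$ at $\varepsilon'=0$. Since $\varepsilon\le c_0/J$, the Schwarz lemma bounds them by $C_\alpha2^{-J}$ at $\varepsilon'=\varepsilon$.

Choose $\delta$ so small that $s\le\delta$ implies $\rho\le J$, and that $(x,s)$ are coordinates for $|s|\le\delta$, uniformly in $d$. The Cartesian operators $\varepsilon\partial$ are then combinations of $\varepsilon\partial_\mu$ and $\partial_\rho$ with uniformly smooth coefficients. This gives (23), and it gives (24) for $s\le\delta/2$. For $s\ge\delta/2$, (24) follows from (23), because $\rho\ge d/C$ there. ∎

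## 3 Exact solutions and error estimates

The data induced by $(\bar g,\bar\varphi)$ on $\{t=0\}$ violate the constraints by $\mathcal O(e^{-c_1d})$. We must correct them while losing less than a factor $e^{c_1d}$. Let $z=(y,S)\in\mathbb T^q\times\mathbb R$, let $A,B$ index these coordinates, and fix $n=m+q+2$.

### 3.1 The linear problem

In suitable variables, the principal part of the linearized constraints is
$$P_0(H,\Pi)=(\partial_A\partial_BH^{AB},\ \partial_B\Pi^{AB}),$$
as in Mao and Tao [MT22]. We invert it with an exponential weight that is steep at the membrane, but whose exponent stays close to $d\log S$ there.

Choose $S_0,S_1>0$ such that $\mathrm{supp}\,\chi\subset\{S_0<S<S_1/2\}$ for $|t|\le T_1$. Take $\Psi_0\in C^\infty(\mathbb R)$ with $\partial_S\Psi_0>0$ such that

- $\Psi_0$ is affine for $S\le0$ and equals $\log S$ on $[S_0,S_1/2]$;
- $\frac14\le S\partial_S\Psi_0\le1$ for $S\ge S_0$, and $S\partial_S\Psi_0=\frac14$ for $S\ge S_1$.

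Given $\Lambda>1$, take a smooth nondecreasing function $\beta$ with $|\beta|\le c_1/8$, whose derivative has compact support and equals $\Lambda$ at $0$. Set
$$\Psi=\Psi_0(S)+\beta(S-F^\circ(y)),\qquad b=\frac{\varepsilon}{|\nabla\Psi|},\qquad \mathbf e=\frac{\nabla\Psi}{|\nabla\Psi|}.$$
Then $\partial_S\Psi>0$, and
$$|b^{|\alpha|}\partial^\alpha(\log b,\mathbf e)|\le C_{\alpha,\Lambda}\,\varepsilon\qquad(\alpha\ne0).\tag{25}$$
Let $H^j_b$ be the Sobolev space with norm $\big(\sum_{|\alpha|\le j}\|b^{|\alpha|}\partial^\alpha\cdot\|^2_{L^2}\big)^{1/2}$. For a pair $W=(W_1,W_2)$ of symmetric tensors define
$$PW=b^2e^{-\Psi/\varepsilon}P_0\big(e^{\Psi/\varepsilon}W_1,\ e^{\Psi/\varepsilon}W_2/b\big).$$

**Lemma 3.1.** *There is $C_0$, independent of $\Lambda$, such that for $d\ge d_0(\Lambda)$ the operator $P:H_b^{n+2}\times H_b^{n+1}\to H_b^n$ has a right inverse of norm at most $C_0$.*

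*Proof.* Freeze $b$ and $\mathbf e$ at a point. At frequency $\xi$, the resulting operator is
$$W\mapsto(\zeta_A\zeta_BW_1^{AB},\ \zeta_BW_2^{AB}),\qquad \zeta=ib\xi+\mathbf e,\qquad |\zeta|^2=1+b^2|\xi|^2 .$$
A right inverse maps $(\phi_1,\phi_2)$ to
$$W_1=\frac{\bar\zeta\otimes\bar\zeta}{|\zeta|^4}\phi_1,\qquad W_2=\frac{\bar\zeta\otimes\phi_2+\phi_2\otimes\bar\zeta}{|\zeta|^2}-\frac{\bar\zeta\otimes\bar\zeta}{|\zeta|^4}\,\zeta_A\phi_2^A .$$
This Fourier multiplier preserves real functions. It gains two and one scaled derivatives, respectively, with a bound depending only on $q$ and $n$.

By (25) there is a partition of unity $\sum\chi_\iota^2=1$ subordinate to balls with centers $z_\iota$ and radii $\varepsilon^{-1/2}b(z_\iota)$. Its overlap is bounded in terms of $q$, and $|b^{|\alpha|}\partial^\alpha\chi_\iota|\le C_\alpha\varepsilon^{1/2}$ for $\alpha\ne0$. Where the radius exceeds the size of the torus, one uses functions of $S$ alone.

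Let $Q_\iota$ be the multiplier frozen at $z_\iota$, and put $Q=\sum\chi_\iota Q_\iota\chi_\iota$. On each ball, $\log b$ and $\mathbf e$ vary by $\mathcal O_\Lambda(\varepsilon^{1/2})$. The commutators with $\chi_\iota$ have the same size. Hence $\|Q\|\le C(q,n)$ and $PQ=1+\mathcal O_\Lambda(\varepsilon^{1/2})$. The required right inverse is $Q(PQ)^{-1}$. ∎

### 3.2 Solving the constraint equations

Initial data consist of a metric $\gamma$ and a second fundamental form $K$ in the variables $z$, the function $\varphi$, and its normal derivative $\pi$. The vacuum constraints for $G$ are $\Phi=(\Phi_1,\Phi_2)=0$, where
$$\Phi_1=\mathrm{Scal}(\gamma)-2\Delta\varphi-(1+\varepsilon)|\mathrm d\varphi|^2+d(d-1)e^{-2\varepsilon\varphi}+(\mathrm{tr}K+\pi)^2-|K|^2-\varepsilon\pi^2,$$
$$\Phi_2=\mathrm{div}_\varphi K-\varepsilon\pi\,\mathrm d\varphi-\mathrm d(\mathrm{tr}K+\pi).$$
Bars denote the data of $(\bar g,\bar\varphi)$, and indices are moved with $\bar\gamma$. We look for corrected data of the form
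$$\big(\bar\gamma+H,\ \bar K+\Pi,\ \bar\varphi-\tfrac12\mathrm{tr}H,\ \bar\pi-\mathrm{tr}\,\Pi\big).\tag{26}$$
Let $\varpi=S^de^{-\Psi_0/\varepsilon}$ for $S\ge S_0$, and $\varpi=1$ otherwise. Then $\varpi\ge1$ everywhere, and $\varpi\ge(S/S_1)^{3d/4}$ for $S\ge S_1$.

**Lemma 3.2.** *For large $d$ there are $H,\Pi$ such that (26) solves the constraints on $\{\rho\ge-4/3\}$, and on this set*
$$\sum_{|\alpha|\le n+2}\|\varpi(\varepsilon\partial)^\alpha H\|_{L^2}+\sum_{|\alpha|\le n+1}\|\varpi(\varepsilon\partial)^\alpha\varepsilon\Pi\|_{L^2}\le Ce^{-3c_1d/4}.$$

*Proof.* Put $\mu=e^{\Psi/\varepsilon}S^{-d}=e^{\beta/\varepsilon}/\varpi$ and $(H,\Pi)=\mu(W_1,W_2/b)$. Under (26), the linearization of $\mathrm{Scal}-2\Delta\varphi-|\mathrm d\varphi|^2$ is
$$\mathrm{div}_{\bar\varphi}\mathrm{div}_{\bar\varphi}H-\langle\mathrm{Ric}(\bar\gamma)-\nabla^2\bar\varphi,H\rangle,$$
and that of $\mathrm{tr}K+\pi$ is $-\langle H,\bar K\rangle$. The principal part of the linearized constraints is therefore exactly $P_0$. On $\{\rho\ge-3/2\}$ we can write
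$$\mu^{-1}b^2\Phi=\mu^{-1}b^2\bar\Phi+PW+\mathcal SW+\mathcal Q(W),$$
with $\mathcal S$ linear and $\mathcal Q$ at least quadratic. Let $\chi_1$ be a cut-off in $\rho$ that vanishes for $\rho\le-3/2$ and equals $1$ for $\rho\ge-4/3$. It suffices to solve
$$PW=-\chi_1\big(\mu^{-1}b^2\bar\Phi+\mathcal SW+\mathcal Q(W)\big).\tag{27}$$

*The linear term.* The quantities $b\partial\log\mu$ and $b\partial\bar\varphi$ are bounded independently of $\Lambda$, since $b/\varepsilon\le4S$. Each coefficient of $\mathcal S$ contains either a factor $\varepsilon$, or one of
$$b\partial\bar\gamma,\qquad b\partial(\bar\varphi-d\log S),\qquad b\bar K,\qquad b\bar\pi,$$
or a scaled derivative of these. By (23) and (25), the coefficients and their first $n$ scaled derivatives are bounded by $C(b/\varepsilon)e^{-\rho/2}+C_\Lambda\varepsilon$. Here $C$ is independent of $\Lambda$, and the first term is absent outside $\mathrm{supp}\,\chi$.

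On a $d$-independent neighborhood of the initial membrane we have $b/\varepsilon\le2/\Lambda$. Outside it, $e^{-\rho/2}\to0$ uniformly as $d\to\infty$. Thus $\|\chi_1\mathcal S\|\le C/\Lambda+o(1)$. We fix $\Lambda$ so that this is less than $1/(4C_0)$ for large $d$.

*The source.* By the Gauss–Codazzi equations, $\bar\Phi$ consists of components of the Einstein tensor of the approximate metric. It is supported where $\mu\ge e^{-c_1d/8}$. By (24), the source term in (27) has norm at most $Ce^{-7c_1d/8}$.

*The nonlinear term.* The expression $b^2\Phi$ is a smooth function of $H$, $b\Pi$ and their scaled derivatives, uniformly in $d$. We have $\mu\le e^{c_1d/8}$ and $b\ge\varepsilon/C$. By the Sobolev and Moser inequalities, $\chi_1\mathcal Q$ has Lipschitz constant at most
$$Cd^{(q+1)/2}e^{c_1d/8}e^{-7c_1d/8}=o(1)$$
on balls of radius $Ce^{-7c_1d/8}$.

Lemma 3.1 and the contraction principle now solve (27) with $\|W\|\le Ce^{-7c_1d/8}$. The stated bound follows from $\varpi\mu\le e^{c_1d/8}$ and $\varepsilon\le Cb$. ∎

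### 3.3 The equations for the error

From now on, capital indices run over $(t,y,S)$. We use Choquet-Bruhat's reduction [CB09, Chapter VI], with the gauge one-form
$$\mathcal V_A=g_{AB}g^{CD}\big(\Gamma^B_{CD}-\bar\Gamma^B_{CD}\big)-\partial_A(\varphi-\bar\varphi).$$
The reduced equations are
$$E_{AB}-\nabla_{(A}\mathcal V_{B)}=0,\qquad \sigma=0.\tag{28}$$
The last term of $\mathcal V$ cancels the second derivatives of $\varphi-\bar\varphi$ in $E$. For the error $\mathsf U=(g-\bar g,\varphi-\bar\varphi)$, system (28) therefore reads
$$\varepsilon^2g^{AB}\partial_A\partial_B\mathsf U=\mathcal G(t,z,\mathsf U,\varepsilon\partial\mathsf U)+\mathrm{Res},\qquad \mathcal G(t,z,0,0)=0.\tag{29}$$
The residual $\mathrm{Res}$ obeys (24). By (23), for small $(\mathsf U,\varepsilon\partial\mathsf U)$ the function $\mathcal G$ is bounded uniformly in $d$, together with its derivatives in these arguments and its scaled derivatives in $(t,z)$.

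As Cauchy data we take (26), together with the lapse and shift of $\bar g$. The time derivatives of lapse and shift are determined by $\mathcal V|_{t=0}=0$. Then $(\mathsf U,\varepsilon\partial_t\mathsf U)|_{t=0}$ is a uniformly smooth function of $(H,\varepsilon\partial H,\varepsilon\Pi)$ that vanishes at zero.

Let $\chi_2$ be a cut-off in $\rho$ that vanishes for $\rho\le-4/3$ and equals $1$ for $\rho\ge-5/4$. We extend the problem to all $z\in\mathbb T^q\times\mathbb R$ as follows. The data and the right-hand side of (29) are multiplied by $\chi_2$. On the left, $g$ is replaced by $\eta+\chi_2(g-\eta)$.

At $\mathsf U=0$ this metric is $\eta+\varkappa\,O^\flat\otimes O^\flat+\mathcal O(\varepsilon)$, with $0\le\varkappa\le e^{3/2}$. Its inverse is $\eta^{-1}-\varkappa\,O\otimes O+\mathcal O(\varepsilon)$. For small $\mathsf U$ it is therefore uniformly Lorentzian, the slices $t=\mathrm{const}$ are uniformly spacelike, and all propagation speeds are at most $2$.

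### 3.4 The final estimates

*Proof of Theorem 1.2(ii).* In the variables $(t,z)/\varepsilon$, the extended problem is a quasilinear wave system with uniformly smooth coefficients. All derivatives of $\log\varpi$ of positive order are bounded in these variables. Put
$$\mathsf E(t)=\sum_{|\alpha|\le n+1}\big\|\varpi(\varepsilon\partial_z)^\alpha(\mathsf U,\varepsilon\partial\mathsf U)(t)\big\|_{L^2}.$$
As long as $\mathsf E\le\varepsilon^{q+1}$, the rescaled Sobolev norm of $\mathsf U$ is small. The standard energy inequality, with the unit normal of the slices as multiplier, and Lemma 3.2 then give
$$\mathsf E(t)\le Ce^{C_1dt}\big(\mathsf E(0)+e^{-c_1d}\big)\le Ce^{C_1dt}e^{-3c_1d/4},$$
where $C_1$ is independent of $d$.

Let $T=\min\{T_1,c_1/(4C_1)\}$. By local existence and continuation for quasilinear wave equations, the solution exists on $[0,T]$ for large $d$ and satisfies $\mathsf E\le Ce^{-c_1d/2}$. Sobolev's inequality, together with the equation for the higher time derivatives, yields (13) with $c=c_1/4$.

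It remains to show that $\mathcal V=0$. At $t=0$ we have $\mathcal V=0$, and the constraints together with (28) imply $\partial_t\mathcal V=0$. Inserting (28) into (2) gives
$$\Box\mathcal V_B+\mathrm{Ric}_B{}^A\mathcal V_A+2\nabla^A\varphi\,\nabla_{(A}\mathcal V_{B)}=0 .$$
On $\{\rho=-1\}$ we have
$$\varepsilon^2g^{-1}(\mathrm d\rho,\mathrm d\rho)=k^2(1-e)+\mathcal O(\varepsilon)<0 .$$
The vector $-\partial_s$ is future directed, so $\rho$ decreases there along every future causal vector. Consequently $\{0\le t\le T,\ \rho\ge-1\}$ lies in the domain of dependence of its initial slice. Hence $\mathcal V=0$ in this region, and $G$ is Ricci-flat. ∎

*Proof of Theorem 1.2(iii).* After rescaling by $k/\varepsilon$ around any point of the surface, $(g,\mathrm d\varphi)$ converges to (15) with $\mathsf h=0$. The convergence holds with first derivatives, uniformly in the point. By compactness it suffices to show that both null expansions are strictly negative in this model.

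The flat metric in the coordinates of (15) is $-(\mathrm dV-\mathrm d\rho)^2+\mathrm d\rho^2+\mathrm dX^2$. Thus $\mathrm dt$ is a positive multiple of
$$\mathrm dV-\mathrm d\rho-B\cdot\mathrm dX+B_0\,\mathrm d\rho,\qquad |B|^2+B_0^2<1 .$$
It is $\eta$-orthogonal to $\mathrm dS\propto\mathrm d\rho+\xi\cdot\mathrm dX$, which gives $B_0=\xi\cdot B$.

The surfaces on which $\rho$ and $V-B\cdot X$ are constant have area density $e^{\rho+\xi\cdot X}Q^{1/2}$, where $Q=1-f|B|^2$. A null normal $\Xi$ has the form $\Xi^\flat=\alpha_1(\mathrm dV-B\cdot\mathrm dX)+\alpha_2\mathrm d\rho$, and it satisfies $\Xi^X=-\alpha_1B$ and $(\Xi^\rho)^2=\alpha_1^2Q$. Its expansion is
$$\Xi^\rho\,\frac{Q+1-|B|^2}{2Q}-\alpha_1B_0 .$$
At $\rho=-1$, a future directed $\Xi$ has $\Xi^\rho<0$. Moreover,
$$|\alpha_1B_0|<|\Xi^\rho|\sqrt{\frac{1-|B|^2}{Q}}\le|\Xi^\rho|\,\frac{Q+1-|B|^2}{2Q}.$$
Both expansions are therefore negative. ∎

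*Proof of Theorem 1.3.* Choose $U'\Subset U_1\Subset U_2\Subset U$, and regard $U_2$ as a subset of a large torus. Section 2 uses only local operations in $y$. It therefore applies with the suprema taken over $U_2$.

Extend the data from a neighborhood of $\overline U_1$ to smooth data (7) on the torus. With a cut-off in $y$, join $(\bar F,\bar v,\bar h,\bar\psi)$ to
$$(F^\circ-t\,v^\circ\!\cdot\partial_yF^\circ,\ v^\circ,\ 0,\ 0)$$
outside that neighborhood. For small $T_1$ and $\delta$, (23) then holds everywhere, and (24) holds over $U_1$.

In Section 3, (24) was used only to bound $\bar\Phi$ in (27) and $\mathrm{Res}$ in (29). Multiply these two terms by a cut-off in $y$ that is supported in $U_1$ and equals $1$ near $\overline{U'}$. All estimates remain valid, and the constraints and (28) hold where this cut-off equals $1$. Since the propagation speed is at most $2$, decreasing $T$ gives $\mathcal V=0$ over $U'$. ∎
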